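\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{thdef}[thm]{Theorem-Definition}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\E{\mathbb E}
\def\eps{\varepsilon}
\def\dd{\mathrm d}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Var}{Var}

\title{Optimal estimation of the quantum relative entropy by deconvolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the estimation of the relative entropy $D(\rho\|\sigma)$ from copies of two unknown quantum states on $\C^d$. As in the classical problem, the likelihood ratio is assumed bounded: $\rho\le\kappa\sigma$. If $\rho$ has rank at most $r$, we prove that the number of copies needed for an additive error $\eps$ is
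\[
\frac{\kappa}{\eps^2}+\min\Big\{\frac{\kappa rd}{\eps\log^2d},\ \frac{\kappa^2r^2}{\eps^2\log^4(\kappa r/\eps)}\Big\}
\]
up to universal constants, for all $d\ge2$, $r\le d$, $\kappa\ge2$ and all $\eps$ below a universal constant. The estimator follows a two-step scheme that comes from free deconvolution. The sampling noise is removed exactly from a resolvent taken far enough from the real axis, and the resulting Cauchy smoothing is undone by a band-limited kernel. Sharp rates were obtained recently for the entropy, the spectrum and the trace distance. For the relative entropy of two unknown states, we know of no earlier estimator using $o(d^2)$ copies. We also bound separately the numbers of copies needed from each state.
\end{abstract}

\noindent AMS 2020: 81P50; 81P17; 62C20; 62G05; 60B20

\section{Introduction}

\subsection{Motivations}

The relative entropy of two density matrices,
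\[
D(\rho\|\sigma)=\tr\rho(\log\rho-\log\sigma),
\]
is the optimal error exponent for testing $\rho$ against $\sigma$ \cite{HP}. The von Neumann entropy, the free energy and the mutual information can all be expressed through it. A basic statistical question is how many copies of $\rho$ and $\sigma$ must be measured to estimate this number.

For probability distributions on $d$ points, the question was answered by Bu, Zou, Liang and Veeravalli \cite{BZLV} and by Han, Jiao and Weissman \cite{HJW}. No uniformly consistent estimator exists without a restriction on the pair. If the likelihood ratio is at most $\kappa$ and the sample sizes are $m$ and $n$, the minimax error has order
\[
\frac{d}{m\log d}+\frac{\kappa d}{n\log d}+\frac{\log\kappa}{\sqrt m}+\sqrt{\frac\kappa n},
\]
under side conditions that include $\kappa\gtrsim\log^2d$.

For quantum states, tomography at constant accuracy takes on the order of $d^2$ copies \cite{HHJWY,OW}. Pelecanos, Spilecki, Tang and Wright \cite{PSTW} showed that the spectrum can be learned with fewer. Nearly quadratic lower bounds were given by Fanizza, O'Donnell and Wadhwa \cite{FOW}, Lee and Jo \cite{LJ}, and Wang \cite{Wang}. Wang's bounds have since been matched for the spectrum by Bakshi, Singh and Tan \cite{BST}, and for the von Neumann entropy and the trace distance by Chen, Gao and Wang \cite{CGW1,CGW2}.

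These results leave the relative entropy open. The term $\tr\rho\log\sigma$ depends on the relative position of two unknown eigenbases, and it is sensitive to the smallest eigenvalues of $\sigma$. Hayashi \cite{Hayashi} treats a known $\sigma$ with on the order of $d^2$ copies. Sreekumar and Berta \cite{SB} obtain limit theorems for plug-in estimators in fixed dimension. For two unknown states, Lowe and Tan \cite{LT} combine dimension reduction with tomography, so their cost is at least quadratic in the larger rank.

Our method comes from another inverse problem. Ma\"ida, Nguyen, Pham Ngoc, Rivoirard and Tran \cite{MNPRT} recover the initial spectral measure of a Dyson Brownian motion from its position at time $t$. Building on \cite{ATV}, they remove the matrix noise from the Cauchy transform on a line $\Im z=\gamma>2\sqrt t$, where their subordination equation is a contraction. This gives the target convolved with the Cauchy density $f_\gamma(v)=\gamma/(\pi(v^2+\gamma^2))$. A band-limited kernel of bandwidth $h$ then removes $f_\gamma$, at a cost exponential in $\gamma/h$. The link with our problem is the identity
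\begin{equation}\label{eq:cauchy}
\log(u^2+\gamma^2)=\int_\R f_\gamma(v)\log\big((u-v)^2\big)\,\dd v .
\end{equation}
In the variable $u=\sqrt\sigma$, the regularized logarithm $\log(\sigma+\gamma^2)$ is a Cauchy convolution of $\log\sigma$. We will see that the sampling noise acts as a contraction once $\gamma^2$ exceeds $\min(d/n,1/\sqrt n)$, and that deconvolving from this height gives the optimal rate.

\subsection{Observations}

For integers $d\ge2$ and $1\le r\le d$ and a real number $\kappa\ge2$, let
\[
\mathcal P(d,r,\kappa)=\{(\rho,\sigma)\text{ states on }\C^d:\ \rho\le\kappa\sigma,\ \rank\rho\le r\}.
\]
No lower bound on the eigenvalues is assumed, and the choice $r=d$ removes the rank condition. We are given $\rho^{\otimes m}\otimes\sigma^{\otimes n}$ and may perform any collective measurement on it.

We call $(m,n)$ \emph{sufficient} if some measurement, depending only on $d,r,\kappa,\eps,m,n$, returns a number within $\eps$ of $D(\rho\|\sigma)$ with probability at least $2/3$ for every pair in $\mathcal P(d,r,\kappa)$. The sample complexity $n^*=n^*(d,r,\kappa,\eps)$ is the least $n$ such that $(n,n)$ is sufficient.

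\subsection{Contributions}

For $x\ge1$ and $M\ge1$, set
\[
\varphi(x)=\frac{x}{\log^2(ex)},\qquad N(d,M)=\min\big\{M\varphi(d),\ \varphi(M)^2\big\}.
\]
Below, $\eps_0$ is a small universal constant, and $\asymp$ denotes equality up to universal factors.

\begin{thm}\label{thm:main}
For all $d\ge2$, $1\le r\le d$, $\kappa\ge2$ and $0<\eps\le\eps_0$,
\[
n^*(d,r,\kappa,\eps)\asymp\frac{\kappa}{\eps^2}+N\Big(d,\frac{\kappa r}{\eps}\Big).
\]
The lower bound applies to the number of copies of $\sigma$ alone, and it holds even when $\rho$ is known.
\end{thm}

This is the rate displayed in the abstract. For $r=d$ and fixed $\kappa$ and $\eps$, it has order $d^2/\log^4d$, which is below the cost of tomography. Moreover, a rank bound on $\rho$ alone makes the complexity bounded uniformly in the dimension, whatever the rank of $\sigma$.

When $\kappa$ is large, far fewer copies are needed from $\rho$ than from $\sigma$.

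\begin{thm}\label{thm:two}
Let $r=d\ge2$, $\kappa\ge2$, $0<\eps\le\eps_0$, and put
\[
m^*=\frac{\log^2\kappa}{\eps^2}+N\Big(d,\frac d\eps\Big).
\]
There are universal constants $C,c>0$ such that:\\
(i) the pair $(m,n)$ is sufficient whenever $m\ge Cm^*$ and $n\ge Cn^*$;\\
(ii) if $\eps\log^2d\le\eps_0\kappa$, every sufficient pair has $m\ge cm^*$, even when $\sigma$ is known.
\end{thm}

The condition in (ii) holds whenever $\kappa\ge\log^2d$, which is the range of the classical results. Outside that condition we do not determine the optimal $m$. Theorem \ref{thm:main} has no such restriction. Taking $\sigma=I/d$ and $\kappa=d$ in (i) recovers the optimal entropy bound of \cite{CGW1} as a special case. We count copies only and make no claim about running time.

The proofs are self-contained, but several ingredients have precedents besides \cite{MNPRT}. Estimating a smooth approximation without bias, and proving optimality by moment matching, is a classical strategy \cite{LNS,WY}. Our variance identity \eqref{eq:isometry} is an instance of the Segal--Bargmann isometry \cite{Bargmann}. It is also a Poissonized form of the Hoeffding decomposition of quantum $U$-statistics \cite{GB}, which \cite{BST} uses for polynomials in the spectrum. In the lower bound, we encode moment-matched eigenvalues in Haar-random directions as Wang does \cite{Wang}, and adapt the classical constructions of \cite{BZLV,HJW}. The main new estimate is Proposition \ref{prop:remainder}, which controls the noise of two non-commuting states at all spectral scales at once.

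\subsection{Overview of the paper}

Section \ref{sec:deconv} constructs the estimator. Section \ref{sec:resolvent} bounds the non-linear part of its fluctuations. Section \ref{sec:mse} deduces its risk and the upper bounds, and Section \ref{sec:lower} proves the lower bounds. Three technical lemmas are proved in the Appendix.

\paragraph*{Notations:} The letters $C,c$ denote positive universal constants that may change from line to line. The operator, Hilbert--Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$. For a random variable, $\|H\|_{L^2}=(\E|H|^2)^{1/2}$. A Ginibre matrix has independent standard complex Gaussian entries, with $\E|Z_{ab}|^2=1$. Inverses and logarithms of states are taken on their supports.

If $\rho\le\kappa\sigma$ and $\rank\rho\le r$, then $\rho^{1/2}\sigma^{-1}\rho^{1/2}$ has norm at most $\kappa$ and rank at most $r$. Hence
\begin{equation}\label{eq:ratio}
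\tr\rho\sigma^{-1}\le\kappa r,\qquad \tr\rho^2\sigma^{-1}\le\kappa .
\end{equation}

\section{Deconvolution of the relative entropy}\label{sec:deconv}

\subsection{Removing the sampling noise}

For a nonzero matrix $A\ge0$, define the state
\[
\Pi(A)=\bigoplus_{a\ge0}\frac{e^{-\tr A}}{a!}A^{\otimes a}.
\]
It consists of a Poisson number of copies of $A/\tr A$, with mean $\tr A$. We first assume that $\Pi(m\rho)\otimes\Pi(n\sigma)$ is observed, for real $m,n\ge1$.

The next statement takes the place of the subordination equation of \cite{MNPRT}. Its proof is given in Section \ref{sec:proofiso}.

\begin{thdef}\label{thm:iso}
Let $\Phi$ be an entire function of two complex $d\times d$ matrices, real on Hermitian pairs. There is a measurement on $\Pi(m\rho)\otimes\Pi(n\sigma)$, not depending on $\rho$ or $\sigma$, whose real outcome $\widehat\Phi$ satisfies, for all states $\rho,\sigma$ and all $\theta\in\R$,
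\begin{equation}\label{eq:isometry}
\E(\widehat\Phi-\theta)^2=\E\big|\Phi(\rho+\xi',\sigma+\xi)-\theta\big|^2\in[0,+\infty].
\end{equation}
Here $Z,Z'$ are independent Ginibre matrices and
\begin{equation}\label{eq:noise}
\xi'=\frac{\rho^{1/2}Z'}{\sqrt m},\qquad \xi=\frac{\sigma^{1/2}Z}{\sqrt n}.
\end{equation}
\end{thdef}

The risk of a quantum measurement is thereby reduced to a question about a non-Hermitian random perturbation. To use this, we need an entire substitute for the logarithm.

\subsection{Deconvolution of the logarithm}

Let $K(z)=c_K(\sin z/z)^6$, where $c_K$ is such that $\int_\R K=1$, and let $K_h(z)=K(z/h)/h$. For $x\ge0$, set
\[
\psi_h(x)=\int_\R K_h(v)\log|x-v^2|\,\dd v .
\]
Since $K$ is even, $u\mapsto\psi_h(u^2)$ is the convolution of $\log(u^2)$ with $K_h$. It is thus obtained from \eqref{eq:cauchy} by deconvolving $f_\gamma$ with the kernel $K_h$. In the next lemma, this operation takes the form of a shift of contour. We write $\Omega_\gamma=\{u^2:u\in\C,\ |\Im u|<\gamma\}$, an open neighbourhood of $[0,+\infty)$.

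\begin{lem}\label{lem:psi}
The function $\psi_h$ extends to an entire function, real on $\R$. For every $\gamma>0$, with the principal logarithm,
\begin{equation}\label{eq:contour}
\psi_h(x)=\int_{\R+i\gamma}K_h(z)\log(x-z^2)\,\dd z,\qquad x\in\Omega_\gamma .
\end{equation}
Moreover, for all $x>0$,
\begin{equation}\label{eq:approx}
|\psi_h(x)-\log x|+|\psi_h(x)-\log x|^2\le\frac{Ch^2}{x},\qquad |\psi_h'(x)|\le\frac Cx .
\end{equation}
\end{lem}

The proof is in the Appendix. We record two elementary estimates on the line $\Im z=\gamma$. First, for $u\ge0$,
\begin{equation}\label{eq:dist}
|u^2-z^2|\ge\gamma\sqrt{u^2+\gamma^2},\qquad |u^2-z^2|\ge\frac{\gamma}{2|z|}(u^2+\gamma^2).
\end{equation}
Indeed, the larger of $|u-z|$ and $|u+z|$ is at least $\sqrt{u^2+|z|^2}$. The smaller is at least $\gamma$. It is also at least $u\gamma/|z|$, the distance from $\pm u$ to the line $\R z$.

Second, since $|K(\zeta)|\le c_Ke^{6|\Im\zeta|}|\zeta|^{-6}$, the substitution $z=h\zeta$ gives
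\begin{equation}\label{eq:cost}
\int_{\R+i\gamma}|K_h(z)|\Big(\frac{|z|}\gamma\Big)^3|\dd z|\le Ce^{6\gamma/h}\qquad\text{for }\gamma\ge h .
\end{equation}
This is the exponential cost of a Cauchy deconvolution.

\subsection{Construction of the estimator of $D(\rho\|\sigma)$}

For $s,n\ge1$, define
\begin{equation}\label{eq:bandwidth}
s_n=\min(s,\sqrt n),\qquad k(s,n)=\max\Big(1,\frac{\log s_n}{700}\Big),\qquad h(s,n)=\frac{1}{k(s,n)}\sqrt{\frac{s_n}n}.
\end{equation}
Then $1\le k(s,n)\le s_n$ and $h(s,n)^2\asymp\varphi(s_n)/n$. In the same way, we write $d_n=\min(d,\sqrt n)$ and $r_m=\min(r,\sqrt m)$.

\begin{definition}\label{def:est}
Let $g=h(r,m)$ and $h=h(d,n)$. The estimator $\widehat D$ is the outcome $\widehat\Phi$ of Theorem-Definition \ref{thm:iso} for the function
\[
\Phi(X,Y)=\tr X\psi_g(X)-\tr X\psi_h(Y).
\]
\end{definition}

\subsection{Proof of Theorem-Definition \ref{thm:iso}}\label{sec:proofiso}

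\noindent\textbf{Step 1:} Construction of the measurement.

A polynomial that is homogeneous of degree $a$ in $X$ and $b$ in $Y$ can be written as $\tr\big(O(X^{\otimes a}\otimes Y^{\otimes b})\big)$ for a unique operator $O$ commuting with the permutations $\mathfrak S_a\times\mathfrak S_b$ of the tensor factors. Define such operators $O_{ab}$ by the expansion
\begin{equation}\label{eq:gen}
e^{m\tr X+n\tr Y}\Phi(X,Y)=\sum_{a,b\ge0}\frac{m^an^b}{a!\,b!}\tr\big(O_{ab}(X^{\otimes a}\otimes Y^{\otimes b})\big).
\end{equation}
Each term is real on Hermitian pairs. So $O_{ab}$ and $O_{ab}^*$ define the same polynomial, and they are equal by uniqueness.

The measurement reads the numbers $(a,b)$ of copies and then measures the observable $O_{ab}$. Replacing $\Phi$ by $\Phi-\theta$ replaces $O_{ab}$ by $O_{ab}-\theta I$, so we may assume $\theta=0$. With $W_{ab}=O_{ab}\big((\rho^{1/2})^{\otimes a}\otimes(\sigma^{1/2})^{\otimes b}\big)$, we have
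\begin{equation}\label{eq:second}
\E\widehat\Phi^2=e^{-m-n}\sum_{a,b}\frac{m^an^b}{a!\,b!}\|W_{ab}\|_2^2 .
\end{equation}

\noindent\textbf{Step 2:} Gaussian form of the second moment.

Since $W_{ab}$ commutes with $\mathfrak S_a\times\mathfrak S_b$, Wick's formula gives
\[
\E\big|\tr\big(W_{ab}(Z'^{\otimes a}\otimes Z^{\otimes b})\big)\big|^2=a!\,b!\,\|W_{ab}\|_2^2 .
\]
Evaluate \eqref{eq:gen} at $(X,Y)=(\xi',\xi)$. The law of $(Z',Z)$ is unchanged when each matrix is multiplied by its own phase. By Parseval's identity in these two phases and Tonelli's theorem, the second moment of the sum is the sum of the second moments. Comparing with \eqref{eq:second},
\[
\E\widehat\Phi^2=\E\Big[e^{2\sqrt m\Re\tr(\rho^{1/2}Z')-m}\,e^{2\sqrt n\Re\tr(\sigma^{1/2}Z)-n}\,|\Phi(\xi',\xi)|^2\Big].
\]
The exponential weight is the density of $(Z'+\sqrt m\rho^{1/2},\,Z+\sqrt n\sigma^{1/2})$ with respect to $(Z',Z)$. This shift turns $(\xi',\xi)$ into $(\rho+\xi',\sigma+\xi)$, which proves \eqref{eq:isometry}. \qed

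\section{Study of the resolvent expansion}\label{sec:resolvent}

In this section, $\rho$ and $\sigma$ are states with $\rho\le\kappa\sigma$ for some $\kappa\ge1$, $\rank\rho\le r$ and $\rank\sigma\le s$. We take $h=h(s,n)$. In \eqref{eq:noise}, we allow $Z'$ to be either independent of $Z$ or equal to $Z$, so as to cover both terms of Definition \ref{def:est}. Expand
\[
\tr\big((\rho+\xi')\psi_h(\sigma+\xi)\big)=\sum_{j\ge0}H_j,
\]
where $H_j$ is a homogeneous polynomial of degree $j$ in $(Z',Z)$.

\begin{proposition}\label{prop:remainder}
We have
\[
\sum_{j\ge2}\|H_j\|_{L^2}\le C\Big(\kappa rh^2+\frac{\sqrt{s_n}}m\Big).
\]
\end{proposition}

We need the following moment bound, proved in the Appendix. It does not involve the dimension.

\begin{lem}\label{lem:wick}
Let $S,T$ be deterministic matrices, let $Z$ be a Ginibre matrix, and let $Z_1$ be $Z$ or an independent copy of $Z$. For $j\ge2$,
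\[
\E\big|\tr\big(SZ_1(TZ)^{j-1}\big)\big|^2\le 2j\,\|S\|_2^2\,\|T\|_2^2\,\big(\|T\|_2^2+j\|T\|^2\big)^{j-2}.
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:remainder}]
Put $\Delta=s_n/n$ and $k=k(s,n)$, so that $h=\sqrt\Delta/k$. Fix $j\ge2$. We use \eqref{eq:contour} at a height that depends on $j$:
\[
\gamma=4\sqrt{\Delta+j/n}.
\]

\noindent\textbf{Step 1:} Expression of $H_j$ through resolvents.

For $z\in\R+i\gamma$ and $t\ge0$, let $R=(\sigma+t-z^2)^{-1}$. For fixed $\xi$ and small $\zeta\in\C$, the spectrum of $\sigma+\zeta\xi$ lies in $\Omega_\gamma$, so \eqref{eq:contour} applies to this matrix. The formula $\log A=\int_0^\infty\big((1+t)^{-1}-(A+t)^{-1}\big)\dd t$ shows that, for $l\ge1$, the coefficient of $\zeta^l$ in $\log(\sigma+\zeta\xi-z^2)$ is $(-1)^{l-1}\int_0^\infty(R\xi)^lR\,\dd t$. By cyclicity of the trace,
\begin{equation}\label{eq:Hj}
H_j=(-1)^{j-1}\int_{\R+i\gamma}K_h(z)\int_0^\infty\Big[\tr\big(SZ(TZ)^{j-1}\big)-\tr\big(S'Z'(TZ)^{j-1}\big)\Big]\dd t\,\dd z,
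\end{equation}
where
\[
T=\frac{R\sigma^{1/2}}{\sqrt n},\qquad S=\frac{R\rho R\sigma^{1/2}}{\sqrt n},\qquad S'=\frac{R\rho^{1/2}}{\sqrt m}.
\]

\noindent\textbf{Step 2:} The noise is a contraction at height $\gamma$.

Since $\gamma^2\ge\Delta=\min(s/n,n^{-1/2})$,
\begin{equation}\label{eq:effective}
\tr\sigma(\sigma+\gamma^2)^{-1}\le\min(s,1/\Delta)\le n\Delta .
\end{equation}
The first inequality of \eqref{eq:dist}, applied to the eigenvalues $u^2$ of $\sigma+t$, gives $R^*R\le\gamma^{-2}(\sigma+\gamma^2)^{-1}$. Hence $\|T\|_2^2\le\Delta/\gamma^2$ and $\|T\|^2\le1/(n\gamma^2)$. Therefore, uniformly in $z$ and $t$,
\begin{equation}\label{eq:contraction}
\|T\|_2^2+j\|T\|^2\le\frac1{16}.
\end{equation}

\noindent\textbf{Step 3:} Integration in $t$.

Let $w=|z|/\gamma\ge1$. The second inequality of \eqref{eq:dist} gives $R^*R\le4w^2(\sigma+t+\gamma^2)^{-2}$. Since $\rho\le\kappa\sigma$, we get $\|\rho^{1/2}R\sigma^{1/2}\|\le\sqrt\kappa\,\|\sigma R\|\le2w\sqrt\kappa$. Thus
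\[
\|S\|_2+\|S'\|_2\le2w\eta\,\|R\rho^{1/2}\|_2,\qquad\text{where }\eta=\sqrt{\kappa/n}+1/\sqrt m .
\]
The same bound on $R^*R$, together with \eqref{eq:ratio} and \eqref{eq:effective}, gives
\[
\int_0^\infty\|R\rho^{1/2}\|_2^2\,\dd t\le4w^2\tr\rho(\sigma+\gamma^2)^{-1}\le4w^2\kappa r,\qquad
\int_0^\infty\|T\|_2^2\,\dd t\le4w^2\Delta .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:tint}
\int_0^\infty\big(\|S\|_2+\|S'\|_2\big)\|T\|_2\,\dd t\le8w^3\eta\sqrt{\kappa r\Delta}.
\end{equation}

\noindent\textbf{Step 4:} Deconvolution and summation over $j$.

Apply Minkowski's inequality and Lemma \ref{lem:wick} to \eqref{eq:Hj}. Using \eqref{eq:contraction}, \eqref{eq:tint} and \eqref{eq:cost}, we obtain
\[
\|H_j\|_{L^2}\le C\sqrt j\,4^{-j}e^{6\gamma/h}\,\eta\sqrt{\kappa r\Delta}.
\]
Since $k\le s_n$,
\[
6\gamma/h=24k\sqrt{1+j/s_n}\le24k+24\sqrt{kj}\le168k+j .
\]
The series $\sum_j\sqrt j\,(e/4)^j$ converges and $\Delta=k^2h^2$, so
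\[
\sum_{j\ge2}\|H_j\|_{L^2}\le Cke^{168k}\eta\sqrt{\kappa rh^2}\le C\big(\kappa rh^2+e^{338k}\eta^2\big).
\]
By \eqref{eq:bandwidth}, $e^{338k}\le C\sqrt{s_n}$. Finally, $\eta^2\le2\kappa/n+2/m$ and $\sqrt{s_n}/n\le C\varphi(s_n)/n\le Ch^2$. The proposition follows.
\end{proof}

\section{Study of the mean squared error}\label{sec:mse}

\subsection{Theoretical results}

\begin{thm}\label{thm:risk}
For all $m,n\ge1$ and $(\rho,\sigma)\in\mathcal P(d,r,\kappa)$,
\begin{equation}\label{eq:risk}
\big\|\widehat D-D(\rho\|\sigma)\big\|_{L^2}\le C\Big(\frac{r\varphi(r_m)}m+\frac{\kappa r\varphi(d_n)}n+\frac{\sqrt{d_n}}m+\frac{\log\kappa}{\sqrt m}+\sqrt{\frac\kappa n}\Big).
\end{equation}
\end{thm}

This is proved in Section \ref{sec:proofrisk}. We first derive the announced sample sizes from it.

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main} and of Theorem \ref{thm:two}(i)]
For $1\le x\le y$, we have $\sqrt x\le C\varphi(x)$ and $\varphi(x)\le C\varphi(y)$. We claim that, for $L,M,n\ge1$,
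\begin{equation}\label{eq:invert}
n\ge L\,N(d,M)\quad\Longrightarrow\quad\frac{\varphi(d_n)}n\le\frac{C}{M\sqrt L}.
\end{equation}
If $n\ge LM\varphi(d)$, this follows from $\varphi(d_n)\le C\varphi(d)$. If $n\ge L\varphi(M)^2$, then $\log(e\sqrt n)\ge c\log(eM)$, and
\[
\frac{\varphi(d_n)}n\le\frac{C}{\sqrt n\log^2(e\sqrt n)}\le\frac{C}{M\sqrt L}.
\]

For Theorem \ref{thm:main}, take $m=n=L\big(\kappa/\eps^2+N(d,\kappa r/\eps)\big)$. Up to constants, the first and third terms of \eqref{eq:risk} are bounded by the second, and the fourth by the fifth. By \eqref{eq:invert}, the right-hand side of \eqref{eq:risk} is at most $C\eps/\sqrt L$.

For Theorem \ref{thm:two}(i), keep this $n$ and take $m=Lm^*$. The first term is bounded by \eqref{eq:invert} with $M=d/\eps$. The third is at most $C\eps/L$, because $N(d,M)\ge cM$. The right-hand side of \eqref{eq:risk} is again at most $C\eps/\sqrt L$.

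Choose the constant $L$ so that this bound is at most $\eps/3$. The error then exceeds $\eps$ with probability at most $1/9$. From $\lceil20m\rceil$ and $\lceil20n\rceil$ copies, we can prepare the Poissonized observation unless one of the two Poisson variables is too large. By Markov's inequality, this has probability at most $1/10$. The total probability of failure is less than $1/3$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:risk}}\label{sec:proofrisk}

Put $B=rg^2+\kappa rh^2$, which has the order of the first two terms of \eqref{eq:risk}. Write $\Phi(\rho+\xi',\sigma+\xi)=\sum_{j\ge0}\Phi_j$, with $\Phi_j$ homogeneous of degree $j$ in $(Z',Z)$. By \eqref{eq:isometry},
\begin{equation}\label{eq:decomp}
\big\|\widehat D-D(\rho\|\sigma)\big\|_{L^2}\le|\Phi_0-D(\rho\|\sigma)|+\|\Phi_1\|_{L^2}+\sum_{j\ge2}\|\Phi_j\|_{L^2}.
\end{equation}

\subsubsection{Upper bound for the bias}

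The support of $\rho$ is contained in that of $\sigma$. By \eqref{eq:approx} and \eqref{eq:ratio},
\[
|\Phi_0-D(\rho\|\sigma)|\le Cg^2\rank\rho+Ch^2\tr\rho\sigma^{-1}\le CB .
\]

\subsubsection{Upper bound for the linear term}

We have $\Phi_1=\tr(G\xi')-\tr(V\xi)$, where
\[
G=\psi_g(\rho)+\rho\psi_g'(\rho)-\psi_h(\sigma)
\]
and $V$ is the derivative of the matrix function $\psi_h$ at $\sigma$ in the direction $\rho$. Hence
\[
\E|\Phi_1|^2=\frac{\|G\rho^{1/2}\|_2^2}m+\frac{\|V\sigma^{1/2}\|_2^2}n .
\]

Let $(q_b,f_b)$ be the eigenvalues and eigenvectors of $\sigma$. In this basis, $V_{ab}$ is $\rho_{ab}$ times the divided difference of $\psi_h$ at $q_a,q_b$. It vanishes if $q_aq_b=0$. Otherwise, $|\psi_h'(x)|\le C/x$ and the inequality between the logarithmic and geometric means give $|V_{ab}|\le C|\rho_{ab}|/\sqrt{q_aq_b}$. Therefore
\[
\|V\sigma^{1/2}\|_2^2\le C\sum_{a,b:\,q_a>0}\frac{|\rho_{ab}|^2}{q_a}=C\tr\rho^2\sigma^{-1}\le C\kappa .
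\]

For $G$, the estimates \eqref{eq:approx} and \eqref{eq:ratio} give
\[
\|G\rho^{1/2}\|_2\le\|(\log\rho-\log\sigma)\rho^{1/2}\|_2+C+C\sqrt B .
\]
Let $(p_a,e_a)$ be the eigenvalues and eigenvectors of $\rho$. As in \cite{NS}, let $\Lambda$ take the value $p_a/q_b$ with probability $p_a|\langle e_a,f_b\rangle|^2$. Then
\[
\|(\log\rho-\log\sigma)\rho^{1/2}\|_2^2=\E\log^2\Lambda,\qquad \E\Lambda=\tr\rho^2\sigma^{-1}\le\kappa,\qquad \E\Lambda^{-1}\le1 .
\]
Markov's inequality gives $\mathbb P(|\log\Lambda|>\log\kappa+t)\le2e^{-t}$ for $t\ge0$. Since $\kappa\ge2$, we get $\E\log^2\Lambda\le C\log^2\kappa$. Using $\sqrt{B/m}\le B+1/m$, we conclude that
\[
\|\Phi_1\|_{L^2}\le C\Big(B+\frac{\log\kappa}{\sqrt m}+\sqrt{\frac\kappa n}\Big).
\]

\subsubsection{Conclusion}

Apply Proposition \ref{prop:remainder} to $\tr X\psi_h(Y)$ with $s=d$. Apply it also to $\tr X\psi_g(X)$, with $(\sigma,\kappa,s,n,Z)$ replaced by $(\rho,1,r,m,Z')$. Since $\sqrt{r_m}/m\le Cg^2$, this gives
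\[
\sum_{j\ge2}\|\Phi_j\|_{L^2}\le C\Big(B+\frac{\sqrt{d_n}}m\Big).
\]
Inserting the three bounds into \eqref{eq:decomp} proves Theorem \ref{thm:risk}. \qed

\section{Study of the lower bounds}\label{sec:lower}

We bound the two terms of each rate separately. States defined on a subspace of $\C^d$ are extended by zero.

\subsection{The parametric terms}\label{sec:param}

The states in this subsection are diagonal, so the experiments are classical. Recall that distinguishing two distributions with success probability $2/3$ requires at least $c/\chi^2$ samples, where $\chi^2$ is their chi-square divergence.

Take $\rho=\diag(1,0)$ and $\sigma=\diag(q,1-q)$, with $q\in\{1/\kappa,e^{3\eps}/\kappa\}$. Both pairs belong to $\mathcal P(d,1,\kappa)$. Their relative entropies $-\log q$ differ by $3\eps$, while $\chi^2\le C\eps^2/\kappa$. Hence $n\ge c\kappa/\eps^2$, even for known $\rho$.

Now take $\sigma=\diag\big(\frac1{2\kappa},1-\frac1{2\kappa}\big)$ and $\rho=\diag(p,1-p)$, with $p\in[\frac13,\frac12]$. Then $\rho\le\kappa\sigma$, and
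\[
\frac{\dd}{\dd p}D(\rho\|\sigma)=\log\frac{p(2\kappa-1)}{1-p}\ge\log\Big(\kappa-\frac12\Big)\ge\frac{\log\kappa}2 .
\]
The values $p=\frac12$ and $p=\frac12-6\eps/\log\kappa$ give a gap of at least $3\eps$, with $\chi^2\le C\eps^2/\log^2\kappa$. Hence $m\ge c\log^2\kappa/\eps^2$ when $r=d$, even for known $\sigma$.

\subsection{Two indistinguishable priors}

The following lemma is proved in the Appendix. We set $c_0=10^{-6}$.

\begin{lem}\label{lem:priors}
For every integer $k\ge2$ and every $\Delta>0$, there are probability measures $\nu_+,\nu_-$ on $[\Delta/(4k^2),\Delta]$ with the same moments up to order $k$ and with mean at most $2\Delta/k^2$, such that
\[
\int\log x\,\dd(\nu_+-\nu_-)\le-c_0,\qquad \int x\log x\,\dd(\nu_+-\nu_-)\ge\frac{c_0\Delta}{k^2}.
\]
\end{lem}

Let $M=\kappa r/\eps$ in the proof of Theorem \ref{thm:main}, and $M=d/\eps$ in the proof of Theorem \ref{thm:two}(ii). Put
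\[
C_1=\frac{256}{c_0},\qquad s=\Big\lfloor\min\Big(\frac d3,\frac M{800C_1}\Big)\Big\rfloor .
\]
We choose a large universal constant $s_0$, and then $\eps_0$ small enough that $M/(800C_1)\ge\max(s_0,r)$.

If $s<s_0$, then $d$ is bounded and $N(d,M)\le CM$. This is at most $C\kappa/\eps$ in the first case and $C/\eps$ in the second, so Section \ref{sec:param} already gives the result. We therefore assume $s\ge s_0$. Note that $r\le3s+2\le4s$. Define
\[
k=\lceil2\log_2s\rceil,\qquad \Delta=\frac{4C_1k^2}M,\qquad \beta=\min\Big(\Delta,\frac1{100s}\Big),\qquad n_0=\frac{\beta s}{4\Delta^2}.
\]
Then $s\Delta\le k^2/200$, so $\beta\in[\Delta/(4k^2),\Delta]$, and $n_0\ge400$ if $s_0$ is large. Since $s\le\min(d,M)$, and either $s\ge cd$ or $s\ge cM$, we also have
\begin{equation}\label{eq:n0}
n_0\ge c\min\Big(\frac{sM}{k^2},\frac{M^2}{k^4}\Big)\ge cN(d,M).
\end{equation}

Under the prior $\mathbb P_\pm$, draw $x_1,\dots,x_s$ independently from $\nu_\pm$, and an independent Haar unitary $U$ on $\C^{2s}$. Set
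\[
A=U\diag(x_1,\dots,x_s,\beta,\dots,\beta)U^*,\qquad \tau=\tr A,\qquad \omega=\frac{1\oplus A}{1+\tau}.
\]
The state $\omega$ acts on $\C e_0\oplus\C^{2s}\subset\C^d$. The mean $\bar\tau$ of $\tau$ is the same under both priors, and $\bar\tau\le2s\Delta/k^2+s\beta\le1/50$. Hence
\begin{equation}\label{eq:mass}
\mathbb P_\pm(\tau>1/3)\le0.06 .
\end{equation}

\begin{proposition}\label{prop:test}
No test using at most $n_0/2$ copies of $\omega$ identifies the prior with probability at least $0.9$ under both $\mathbb P_+$ and $\mathbb P_-$.
\end{proposition}

\begin{proof}
By Chebyshev's inequality, $\Pi(n_0(1\oplus A))$ contains at least $n_0/2$ copies of $\omega$ with probability at least $0.99$. So it is enough to prove that
\begin{equation}\label{eq:tv}
\big\|\E_+\Pi(n_0(1\oplus A))-\E_-\Pi(n_0(1\oplus A))\big\|_1\le2/s .
\end{equation}

We change the laws of the $x_i$ from $\nu_+$ to $\nu_-$ one at a time. At step $i$, condition on the other $x_l$ and on the corresponding $s-1$ columns of $U$. Then
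\[
1\oplus A=A_0+(x_i-\beta)vv^*,
\]
where $A_0$ is fixed and positive definite, and $v$ is a uniform unit vector in a subspace of dimension $s+1$ on which $A_0$ acts as $\beta I$. Let $W$ be the difference of the two conditional averages of $\Pi(n_0(1\oplus A))$, and let $\Pi_0=\Pi(n_0A_0)$. H\"older's inequality gives
\[
\|W\|_1^2\le\|\Pi_0^{-1/4}W\Pi_0^{-1/4}\|_2^2=\tr\big(W\Pi_0^{-1/2}W\Pi_0^{-1/2}\big).
\]
For positive matrices $A_1,A_2$, summing over the number of copies gives
\[
\tr\big(\Pi(n_0A_1)\Pi_0^{-1/2}\Pi(n_0A_2)\Pi_0^{-1/2}\big)=\exp\Big(n_0\tr\big[(A_1-A_0)A_0^{-1/2}(A_2-A_0)A_0^{-1/2}\big]\Big).
\]
For two independent draws $(x,v)$ and $(x',v')$, the exponent equals $n_0(x-\beta)(x'-\beta)|\langle v,v'\rangle|^2/\beta$. Moreover,
\[
\E|\langle v,v'\rangle|^{2j}=\frac{j!}{(s+1)\cdots(s+j)}\le\frac{j!}{s^j}.
\]
Expanding the exponential, and using the matching moments and $|x-\beta|\le\Delta$, we find
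\[
\|W\|_1^2\le\sum_{j\ge0}\Big(\frac{n_0}{\beta s}\Big)^j\Big(\int(x-\beta)^j\,\dd(\nu_+-\nu_-)\Big)^2\le4\sum_{j>k}4^{-j}\le\frac4{s^4}.
\]
Averaging over the conditioning and summing the $s$ steps proves \eqref{eq:tv}.
\end{proof}

In the next two subsections, we replace a given estimator by the median of a bounded number of independent runs. Its probability of failure is then at most $0.01$. We write $\ell=\log(4k^2)$. The spectrum of $\log A$ lies in a fixed interval of length $\ell$, which contains $\log\beta$.

\subsection{Proof of the lower bound in Theorem \ref{thm:main}}

Take $\sigma=\omega$. Let $r'=\min(r,s)\ge r/4$, fix orthonormal vectors $e_1,\dots,e_{r'}$ in $\C^{2s}$, and put $p=\kappa r'C_1/(4M)$. Then $C_1\eps/16\le p\le C_1\eps/4\le1$. Consider the two known states
\[
\rho_0=e_0e_0^*,\qquad \rho_1=\frac1{r'}\sum_{i=1}^{r'}y_iy_i^*,\quad\text{where }y_i=\sqrt{1-p}\,e_0+\sqrt p\,e_i .
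\]
The inequality $|a+b|^2\le\frac32|a|^2+3|b|^2$ shows that both are bounded above by $\frac32\oplus\frac{3p}{r'}I$. On the event $\tau\le1/3$, we have $\sigma\ge\frac34\big(1\oplus\frac{C_1}MI\big)$. On this event, both $(\rho_0,\sigma)$ and $(\rho_1,\sigma)$ therefore belong to $\mathcal P(d,r,\kappa)$.

The normalization $1+\tau$ cancels in the difference of the two relative entropies:
\[
D(\rho_0\|\sigma)-D(\rho_1\|\sigma)+\tr\rho_1\log\rho_1=pF,\qquad F:=\frac1{r'}\sum_{i=1}^{r'}\langle e_i,(\log A)e_i\rangle .
\]
So an estimator using $n$ copies of $\sigma$ yields, from $Cn$ copies of $\omega$, an estimate of $F$ with error at most $2\eps/p\le c_0/8$. By \eqref{eq:mass}, it fails with probability at most $0.08$.

We have $\E_\pm F=\frac12\int\log x\,\dd\nu_\pm+\frac12\log\beta$, so the two means differ by at least $c_0/2$. Given $x_1,\dots,x_s$, the variable $\langle e_i,(\log A)e_i\rangle$ is an average of the $2s$ eigenvalues of $\log A$, with weights uniform on the simplex. Its conditional variance is at most $\ell^2/(2s+1)$, and its conditional mean has variance at most $\ell^2/(4s)$. Hence $\Var_\pm F\le\ell^2/s$. For $s_0$ large, $F$ is within $c_0/10$ of its mean with probability at least $0.99$.

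Comparing the estimate of $F$ with the midpoint of the two means thus identifies the prior with probability at least $0.9$. Proposition \ref{prop:test} and \eqref{eq:n0} force $n\ge cN(d,\kappa r/\eps)$. Together with Section \ref{sec:param}, this completes the proof of Theorem \ref{thm:main}. \qed

\subsection{Proof of Theorem \ref{thm:two}(ii)}

Here $M=d/\eps$ and $d/4\le s\le d/3$, so that $C_1k^2\eps\le s\Delta\le2C_1k^2\eps$. Take $\rho=\omega$ and the known state $\sigma=(1-2s\beta)\oplus\beta I_{2s}$.

For $\eps_0$ small, the condition $\eps\log^2d\le\eps_0\kappa$ gives $100s\Delta\le\kappa$. Hence $\Delta\le\kappa\beta$ and $\rho\le\kappa\sigma$. We also have $\rho\le4k^2\sigma$, so $0\le D(\rho\|\sigma)\le\ell$. A direct computation gives
\begin{equation}\label{eq:Fprime}
F':=\sum_{i=1}^sx_i\log\frac{x_i}\beta=(1+\tau)\big(D(\rho\|\sigma)+\log(1+\tau)\big)+\log(1-2s\beta).
\end{equation}
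By Lemma \ref{lem:priors}, $\E_+F'-\E_-F'\ge c_0s\Delta/k^2\ge256\eps$. The standard deviations of $F'$ and of $(\ell+2)\tau$ are at most
\[
(\ell+2)\sqrt s\,\Delta\le\frac{2C_1k^2(\ell+2)}{\sqrt s}\,\eps .
\]
For $s_0$ large, both variables are within $\eps$ of their means with probability at least $0.99$.

In the right-hand side of \eqref{eq:Fprime}, replace $\tau$ by $\bar\tau$ and $D(\rho\|\sigma)$ by its estimate. If $\tau\le1/3$ and the estimate is accurate, this changes the value by at most $\frac43\eps+(\ell+2)|\tau-\bar\tau|$. So an estimator using $m$ copies of $\rho$ yields, from $Cm$ copies of $\omega$, a number within $4\eps$ of $\E_\pm F'$ with probability at least $0.9$. This identifies the prior.

Proposition \ref{prop:test} and \eqref{eq:n0} force $m\ge cN(d,d/\eps)$. Together with Section \ref{sec:param}, this gives $m\ge cm^*$. \qed

\appendix
\section{Proof of technical lemmas}

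\subsection{Proof of Lemma \ref{lem:psi}}

Let $x\ge0$. For $\Im z>0$, the number $x-z^2$ avoids $(-\infty,0]$, so $z\mapsto\log(x-z^2)$ is holomorphic in the upper half-plane. Its boundary value at $v\in\R$ has real part $\log|x-v^2|$ and an imaginary part that is odd in $v$. Its singularities at $\pm\sqrt x$ are logarithmic. The kernel $K_h$ is even and is $O(|z|^{-6})$ in horizontal strips. Cauchy's theorem therefore gives \eqref{eq:contour} for $x\ge0$.

For complex $x$, the quantity $(\Im\sqrt x)^2=(|x|-\Re x)/2$ does not decrease when $x$ moves to the left. Hence $z^2-t\notin\Omega_\gamma$ when $\Im z=\gamma$ and $t\ge0$. It follows that the right-hand side of \eqref{eq:contour} is holomorphic on $\Omega_\gamma$. These connected sets increase to $\C$, so the formulas define one entire function. It is real on $[0,+\infty)$, hence on $\R$.

Since $\psi_h(x)=\log h^2+\psi_1(x/h^2)$, it suffices to prove \eqref{eq:approx} for $h=1$. For $x\le1$, the first bound holds because $\psi_1$ is bounded on $[0,1]$. For $x=u^2$ with $u\ge1$,
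\[
\psi_1(x)-\log x=\int_\R K(v)\log|1-v^2/u^2|\,\dd v .
\]
On $|v|\le u/2$, the logarithm is at most $2v^2/u^2$ in absolute value, which contributes $O(u^{-2})$. On $|v|>u/2$, the bound $K(v)\le c_Kv^{-6}$ and the substitution $v=uy$ give $O(u^{-5})$. Hence $|\psi_1(x)-\log x|\le C/x$, and the first bound follows.

For the second bound, differentiate \eqref{eq:contour} with $\gamma=1$ and use \eqref{eq:dist}:
\[
|\psi_1'(x)|\le\int_{\R+i}\frac{|K(z)|}{|x-z^2|}|\dd z|\le\frac2{x+1}\int_{\R+i}|zK(z)|\,|\dd z|\le\frac Cx .
\]
This proves the lemma. \qed

\subsection{Proof of Lemma \ref{lem:wick}}

Put $T_1=S$, and $T_l=T$, $Z_l=Z$ for $2\le l\le j$. Let $\mathsf c$ be the cycle $l\mapsto l+1$ modulo $j$. The trace to be estimated is
\[
\sum_{a,b}\prod_{l=1}^j(T_l)_{a_lb_l}(Z_l)_{b_la_{\mathsf c(l)}} .
\]
Write its complex conjugate with indices $a',b'$. By Wick's formula, the second moment is a sum over $\pi\in\mathfrak S_j$, restricted to $\pi(1)=1$ if $Z_1$ is independent of $Z$. The term $\pi$ imposes $b_l=b'_{\pi(l)}$ and $a_{\mathsf c(l)}=a'_{\mathsf c\pi(l)}$ for all $l$. With $\lambda=\mathsf c\pi^{-1}\mathsf c^{-1}\pi$, this term equals
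\[
\sum_a\prod_{l=1}^j\big(T_lT_{\pi(l)}^*\big)_{a_la_{\lambda(l)}} .
\]
It is a product of traces, one for each cycle of $\lambda$.

Bound each trace by the Hilbert--Schmidt norms of two of its factors times the operator norms of the others. The factors $S$ and $S^*$ each occur once in the whole product, so both can be given the Hilbert--Schmidt norm. If $\lambda$ has $\#\lambda$ cycles, the term is therefore at most
\[
\|S\|_2^2\,\|T\|_2^{2(\#\lambda-1)}\,\|T\|^{2(j-\#\lambda)}
\]
in absolute value.

The centralizer of $\mathsf c$ has $j$ elements, so each $\lambda$ comes from at most $j$ permutations $\pi$. Using $\sum_{\lambda\in\mathfrak S_j}x^{\#\lambda-1}y^{j-\#\lambda}=\prod_{i=1}^{j-1}(x+iy)$, we bound the second moment by
\[
j\,\|S\|_2^2\prod_{i=1}^{j-1}\big(\|T\|_2^2+i\|T\|^2\big).
\]
The factor $i=1$ is at most $2\|T\|_2^2$, and the others are at most $\|T\|_2^2+j\|T\|^2$. \qed

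\subsection{Proof of Lemma \ref{lem:priors}}

We use the normalized Lebesgue measure on the circle and the Jackson kernel
\[
J(\theta)=\frac1{b_k}\Big(\frac{\sin(k\theta/2)}{\sin(\theta/2)}\Big)^4=\frac1{b_k}\Big(\sum_{|l|<k}(k-|l|)e^{il\theta}\Big)^2,\qquad b_k=\frac{2k^3+k}3 .
\]
It is a probability density. Its Fourier coefficients $J_l$ are nonnegative and vanish for $|l|>2k-2$. Moreover,
\[
\sum_lJ_l=J(0)\ge k,\qquad \int\sin^2(\theta/2)J(\theta)\le\frac k{b_k}\le\frac3{2k^2}.
\]
Let $\alpha=1-1/k$, and let $\nu_\pm$ be the image of the density $J(\theta)(1\pm\cos3k\theta)$ under the map
\[
x(\theta)=\frac\Delta4|1-\alpha e^{i\theta}|^2=\Delta\Big(\frac1{4k^2}+\alpha\sin^2\frac\theta2\Big)\in\Big[\frac\Delta{4k^2},\Delta\Big].
\]
The function $J(\theta)\cos3k\theta$ is orthogonal to all trigonometric polynomials of degree at most $k$. So $\nu_+$ and $\nu_-$ are probability measures with the same moments up to order $k$. Their mean is $\int xJ\le2\Delta/k^2$.

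If the even function $f(x(\theta))$ has Fourier coefficients $f_j$, then
\[
\int f\,\dd(\nu_+-\nu_-)=2\sum_lJ_l\,f_{3k+l}.
\]
Only indices $j=3k+l$ with $k<j<5k$ occur, and for these $\alpha^j\ge4^{-5}$.

For $f(x)=\log x$, we have $f_j=-\alpha^j/j$, so the integral is at most $-\frac25\,4^{-5}\le-c_0$.

For $f(x)=x\log x$, multiplying the Fourier series of $\log x(\theta)$ by $x(\theta)$ gives, for $j\ge2$,
\[
f_j=\frac{\Delta\alpha^j}4\Big(\frac1{j(j-1)}-\frac{\alpha^2}{j(j+1)}\Big)\ge\frac{\Delta\alpha^j}{2j^3}.
\]
The integral is then at least $4^{-5}\Delta/(125k^2)\ge c_0\Delta/k^2$. \qed

{\footnotesize
\begin{thebibliography}{99}

\bibitem{ATV} O.~Arizmendi, P.~Tarrago, and C.~Vargas. Subordination methods for free deconvolution. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 56, 2020.

\bibitem{BST} A.~Bakshi, A.~V. Singh, and X.~Tan. Optimal spectrum estimation. arXiv:2609.30171, 2026.

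\bibitem{Bargmann} V.~Bargmann. On a Hilbert space of analytic functions and an associated integral transform, I. \emph{Comm. Pure Appl. Math.}, 14, 1961.

\bibitem{BZLV} Y.~Bu, S.~Zou, Y.~Liang, and V.~V. Veeravalli. Estimation of KL divergence: optimal minimax rate. \emph{IEEE Trans. Inform. Theory}, 64, 2018.

\bibitem{CGW1} Z.~Chen, M.~Gao, and Q.~Wang. Optimal von Neumann entropy estimation. arXiv:2608.11151, 2026.

\bibitem{CGW2} Z.~Chen, M.~Gao, and Q.~Wang. Optimal trace distance estimation. arXiv:2611.32530, 2026.

\bibitem{FOW} M.~Fanizza, R.~O'Donnell, and C.~Wadhwa. Spectrum estimation is almost as hard as tomography. arXiv:2607.29680, 2026.

\bibitem{GB} M.~Gu\c{t}\u{a} and C.~Butucea. Quantum $U$-statistics. \emph{J. Math. Phys.}, 51, 2010.

\bibitem{HHJWY} J.~Haah, A.~W. Harrow, Z.~Ji, X.~Wu, and N.~Yu. Sample-optimal tomography of quantum states. \emph{IEEE Trans. Inform. Theory}, 63, 2017.

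\bibitem{HJW} Y.~Han, J.~Jiao, and T.~Weissman. Minimax estimation of divergences between discrete distributions. \emph{IEEE J. Sel. Areas Inform. Theory}, 1, 2020.

\bibitem{Hayashi} M.~Hayashi. Measuring quantum relative entropy with finite-size effect. \emph{Quantum}, 9, 2025.

\bibitem{HP} F.~Hiai and D.~Petz. The proper formula for relative entropy and its asymptotics in quantum probability. \emph{Comm. Math. Phys.}, 143, 1991.

\bibitem{LJ} G.~J. Lee and S.~Jo. Fidelity estimation to a known quantum state is nearly quadratic in the smaller rank. arXiv:2608.01770, 2026.

\bibitem{LNS} O.~Lepski, A.~Nemirovski, and V.~Spokoiny. On estimation of the $L_r$ norm of a regression function. \emph{Probab. Theory Related Fields}, 113, 1999.

\bibitem{LT} A.~Lowe and X.~Tan. Random dimension reduction and learning symmetric properties of quantum states. arXiv:2606.23592, 2026.

\bibitem{MNPRT} M.~Ma\"ida, T.~D. Nguyen, T.~M. Pham Ngoc, V.~Rivoirard, and V.~C. Tran. Statistical deconvolution of the free Fokker-Planck equation at fixed time. arXiv preprint, June 2020.

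\bibitem{NS} M.~Nussbaum and A.~Szko{\l}a. The Chernoff lower bound for symmetric quantum hypothesis testing. \emph{Ann. Statist.}, 37, 2009.

\bibitem{OW} R.~O'Donnell and J.~Wright. Efficient quantum tomography. In \emph{Proc. 48th ACM Symposium on Theory of Computing}, 2016.

\bibitem{PSTW} A.~Pelecanos, J.~Spilecki, E.~Tang, and J.~Wright. The Keyl-Werner algorithm is not optimal for spectrum estimation. arXiv:2607.27117, 2026.

\bibitem{SB} S.~Sreekumar and M.~Berta. Limit distribution theory for quantum divergences. \emph{IEEE Trans. Inform. Theory}, 71, 2025.

\bibitem{Wang} Q.~Wang. A unified complexity framework for quantum property testing. arXiv:2608.02600, 2026.

\bibitem{WY} Y.~Wu and P.~Yang. Minimax rates of entropy estimation on large alphabets via best polynomial approximation. \emph{IEEE Trans. Inform. Theory}, 62, 2016.

\end{thebibliography}}
\end{document}
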